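\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{Linearization of finite group actions on quadric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PGL}{\mathsf{PGL}}
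\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Bl}{\operatorname{Bl}}

\begin{document}

\begin{abstract}
We determine all linearizable actions of finite groups on smooth quadric threefolds.
\end{abstract}

\maketitle

\section{Introduction}

Consider a faithful regular action of a finite group $G$ on a smooth projective rational variety. The action is {\em linearizable} if the variety is equivariantly birational to $\bP(W)$ for a linear representation $W$ of $G$. Deciding when this happens is the equivariant form of the rationality problem. For surfaces the answer is known \cite{DI}, \cite{PSY}. In dimension three it has remained open even for the smooth quadric $X\subset\bP^4$ (see \cite{HT}, \cite{CMTZ}).

Hassett and Tschinkel \cite{HT} linearized actions preserving a point or a line of $X$, and constructed many {\em stable} linearizations, i.e., linearizations of $X\times\bP^m$. Cheltsov, Tschinkel, and Zhang then showed that an action on $X$ is stably linearizable exactly when every abelian subgroup has a fixed point \cite[Theorem 4.1]{CTZuni}. Linearizability itself was decided in a number of cases. It holds for certain dihedral actions \cite[Section 6]{HT} and for the Frobenius group $\fF_{20}=C_5\rtimes C_4$ \cite[Section 6]{CTZcubic}. It fails for an action of $\fS_3\times C_2^2$ \cite[Example 9.2]{TYZ}, and for the actions of $\fS_5$ and $\fA_5$ without fixed points \cite{CSZ}, \cite{PZ}.

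In this paper we give the complete answer.

\begin{theo}\label{theo:main}
A faithful action of a finite group $G$ on a smooth complex quadric threefold $X$ is linearizable if and only if one of the following holds:
\begin{itemize}
\item $G$ fixes a point of $X$ or preserves a line in $X$;
\item $G$ is dihedral;
\item $G\simeq \fF_{20}$ or $G\simeq\GL_2(\bF_3)$.
\end{itemize}
\end{theo}

The main difficulty is to obstruct linearization of the many solvable groups whose actions are stably linearizable. We do this with four invariants. Three are parity counts built from the weights of a normal abelian subgroup. They are modeled on the symbols of Kontsevich, Pestun, and Tschinkel \cite{KPT} and the Burnside groups of Kresch and Tschinkel \cite{KT}. The fourth is needed only for $\fS_4$. It counts atoms, in the sense of \cite{KKPY}, \cite{CKK}, on a fourfold obtained by twisting the threefold over a curve, and it relies on Iritani's blowup formula \cite{Iritani}. For $\fA_5$ we use the theorem of Pinardin and Zhang \cite{PZ}.

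Section~\ref{sect:gen} fixes notation and describes fixed loci of blowups. In Section~\ref{sect:lin} we construct the linearizations; these include the two dihedral actions left open in \cite[Remark 6.6]{HT}. Section~\ref{sect:weights} introduces the parity invariants, and Section~\ref{sect:atoms} treats $\fS_4$. In Section~\ref{sect:class} we show that no other subgroup of $\SO_5$ escapes these obstructions. We also find that stable linearizability is equivalent to linearizability of a $2$-Sylow subgroup; see Corollary~\ref{coro:sylow}.

\section{Group actions, blowups, and weights}
\label{sect:gen}

The base field is $\bC$. Unless stated otherwise, varieties are smooth and projective, and actions are faithful. We write $\fD_n$ for the dihedral group of order $2n$. A {\em Klein group} is a copy of $\fD_2=C_2^2$, and a {\em polyhedral group} is one of $\fA_4,\fS_4,\fA_5$.

\subsection{The quadric}
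Put
$$
X=\{x_1x_2+x_3x_4=x_5^2\}\subset\bP(V),\qquad \operatorname{Aut}(X)=\SO(V)=\SO_5 .
$$
The representation $V$ determines a $G$-action on $X$ up to isomorphism. The tangent space to $X$ at $[v]$ is $\operatorname{Hom}(\bC v,v^\perp/\bC v)$.

The diagonal torus $\sT$ acts on $V$ with characters $\pm e_1,\pm e_2,0$. Its four fixed points on $X$ are the vertices of a square of lines, and the Weyl group $\fD_4$ is the symmetry group of this square. Every lift of its central element $-1$ is $\sT$-conjugate to
$$
\iota:(x_1,\ldots,x_5)\mapsto(x_2,x_1,x_4,x_3,x_5).
$$

Following \cite{HT}, an action is {\em anisotropic} if it preserves no point and no line of $X$. In that case $V$ is an orthogonal sum of pairwise nonisomorphic irreducible representations \cite[Proposition 3.7]{HT}.

\subsection{Blowups}\label{subsect:blowup}
Linearizability passes to subgroups. A linearizable action of an abelian group has a fixed point \cite[Appendix]{RY}.

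By equivariant weak factorization \cite{AKMW}, \cite{AT}, a $G$-birational map is a composition of blowups and blowdowns with smooth invariant centers. The centers avoid any prescribed invariant open set on which the map is an isomorphism. We may assume that $G$ permutes the components of each center transitively.

Let $\tilde Y\to Y$ be such a blowup, with center $B$ and normal bundle $\cN$, and let $A\subseteq G$ be abelian. The {\em weights} at an $A$-fixed point are the characters of $A$ on the tangent space, written additively. The components of $\tilde Y^A$ are of two kinds:
\begin{itemize}
\item proper transforms of the components of $Y^A$ not contained in $B$, which keep their weights;
\item {\em new components} $\bP(\cN_b|_{B'})$, where $B'$ is a component of $B^A$ and $\cN_b$ is the eigenbundle for a weight $b\neq0$.
\end{itemize}
If $b=b_1,b_2,\ldots,b_r$ are the weights of $\cN|_{B'}$, the weights along the new component are those of the tangent bundle of $B$, together with
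$$
b,\ b_2-b,\ \ldots,\ b_r-b .
$$
Finally, $B'$ is a component of $Y^A$ exactly when no $b_j$ vanishes.

\section{Linearization constructions}
\label{sect:lin}

We prove that the conditions of Theorem~\ref{theo:main} are sufficient.

\begin{prop}[{\cite[Theorem 3.5, Corollary 3.6]{HT}}]\label{prop:iso}
An action on $X$ that is not anisotropic is linearizable.
\end{prop}

\begin{proof}
If there is a fixed point, project from it. If there is an invariant line $\bP(U)$, then $V=U\oplus U^\vee\oplus\mathbf 1$. Projection from the line makes $X$ birational to the projectivization of an equivariant vector bundle over $\bP(U^\vee\oplus\mathbf 1)$. The action on this plane is faithful, so the No-Name Lemma applies \cite[Section 2.2]{HT}.
\end{proof}

\begin{prop}\label{prop:dihedral}
Every action of a dihedral group on $X$ is linearizable.
\end{prop}

\begin{proof}
We may assume that the action of $G=\fD_n$ is anisotropic. Let $\varepsilon$ be the character whose kernel is the rotation subgroup. Either $V$ has two irreducible summands of dimension two, or it has one such summand and three distinct characters. In the latter case two of the characters have product $\varepsilon$. So $V$ always contains two orthogonal invariant nondegenerate planes of determinant $\varepsilon$. In suitable coordinates $G=\langle\rho,\iota\rangle$, where $\rho\in\sT$ acts on the affine quadric
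$$
x_1x_2+x_3x_4=1
$$
with weights $(\alpha,-\alpha,\beta,-\beta)$ modulo $n$.

The formula
$$
(x_1,x_2,x_3,x_4)\mapsto\left(\frac1{x_1},\ \frac1{x_2},\ \sqrt{-1}\,\frac{x_3}{x_1},\ \sqrt{-1}\,\frac{x_4}{x_2}\right)
$$
defines a birational self-map of this quadric. It commutes with $\iota$ and changes $(\alpha,\beta)$ to $(-\alpha,\beta-\alpha)$. The permutations $x_1\leftrightarrow x_2$ and $(x_1,x_2)\leftrightarrow(x_3,x_4)$ also commute with $\iota$, and change $(\alpha,\beta)$ to $(-\alpha,\beta)$ and $(\beta,\alpha)$. By the Euclidean algorithm we reach $\beta=0$. Then $G$ fixes $(0,0,1,1)$.
\end{proof}

\begin{rema}
The self-map comes from multiplicativity of the binary form $x_1x_2$, a familiar source of birational maps of quadrics over nonclosed fields \cite{Totaro}. Proposition~\ref{prop:dihedral} also linearizes the actions of $\fS_3$ and $\fD_6$ on the Burkhardt quartic that are shown in \cite[Section 7]{CTZburk} to be birational to actions on $X$.
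\end{rema}

\begin{prop}\label{prop:gl}
Every action of $\GL_2(\bF_3)$ on $X$ is linearizable.
\end{prop}

\begin{proof}
Identify the chart $x_5=1$ with $\SL_2$, on which $\SO_4=(\SL_2\times\SL_2)/\mu_2$ acts by left and right multiplication. Let $G\subset\SO_4$ be the preimage of the graph
\begin{equation}\label{eqn:graph}
\fS_4\hookrightarrow\fS_3\times\fS_4\subset\PGL_2\times\PGL_2
\end{equation}
of a surjection $\fS_4\to\fS_3$. This double cover of $\fS_4$ contains the quaternion group, and transpositions lift to involutions, so $G\simeq\GL_2(\bF_3)$. It acts irreducibly on $2\times2$ matrices. The other faithful irreducible representations of $G$ are two-dimensional and not self-dual, and would be isotropic in $V$. Hence this is the only anisotropic action.

Let $\sS\subset\SL_2$ be the diagonal torus and $j=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The preimage of $\fS_3$ in $\SL_2$ is $\mu_3\rtimes\langle j\rangle$. Thus
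$$
g\cdot x=c_gn_g\,x\,h_g^{-1},\qquad c_g\in\mu_3\subset\sS,\quad n_g\in\langle j\rangle,
$$
and $g*x=n_gxh_g^{-1}$ is a second action of $G$ on $X$. The second action preserves a line, formed by the matrices with columns in an eigenspace of $j$. We show that the two actions are birational.

Both induce the same faithful action of $\fS_4$ on the surface $\sS\backslash\SL_2$. Let $\fS_4$ act on $\sS\subset\bP^1$ by $\lambda\mapsto c_gn_g\lambda n_g^{-1}$. This is the projectivization of the irreducible two-dimensional representation $U$ of $\fS_3$. The No-Name Lemma gives a nonzero equivariant rational map $\sS\backslash\SL_2\dashrightarrow U$. Since $\bP(U)$ has no fixed point, we obtain a dominant equivariant map $\varphi:\sS\backslash\SL_2\dashrightarrow\sS$. The birational map $\Phi(x)=\varphi(\sS x)\,x$ satisfies
$$
\Phi(g*x)=c_gn_g\varphi(\sS x)n_g^{-1}\,n_gxh_g^{-1}=g\cdot\Phi(x).
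$$
Now apply Proposition~\ref{prop:iso}.
\end{proof}

The last case also follows from \cite[Section 6]{CTZcubic}. We include a short proof, using the classical link centered at an elliptic quintic.

\begin{prop}\label{prop:f20}
The action of $\fF_{20}$ on $X$ is linearizable.
\end{prop}

\begin{proof}
The irreducible representations of $G=\fF_{20}$ are four characters and one representation $V_4$ of dimension four. So there is a single action, with $V=V_4\oplus\det V_4$.

Let $E=\bC/\bZ[i]$ and realize $G$ as $E[2+i]\rtimes\mu_4$. The invariant divisor $E[2+i]$ embeds $E$ equivariantly as a quintic in $\bP(V_4\oplus\chi)$, for some character $\chi$. Its ideal is generated by a five-dimensional space of quadrics, so some invariant quadric $Q$ contains $E$.

Suppose that $Q$ is singular. Then it is a cone over a smooth quadric surface with vertex $\bP(\chi)\notin E$, and $E$ projects to an invariant cycle of degree five on that surface. But $G$ does not embed in $\PGL_2\times\PGL_2$, so it exchanges the rulings, and invariant cycles have even degree. Hence $Q\simeq X$.

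The remaining quadrics through $E$ define an equivariant morphism from $\Bl_EQ$ to the projectivization of a four-dimensional representation. With $\mathcal H$ the hyperplane class and $\mathcal E$ the exceptional divisor, its degree is $(2\mathcal H-\mathcal E)^3=16-30+15=1$.
\end{proof}

\section{Obstructions from weights}
\label{sect:weights}

The invariants in this section take values in $\bF_2$. Each is checked directly against the blowups of Section~\ref{subsect:blowup}.

\subsection{Signs}
Let $p$ be an odd prime. Choose a function $t:\bF_p^\times\to\bF_2$ with
$$
t(-x)=t(x)+1,\qquad t(1)\neq t(2),
$$
and put $f(x,y)=1+t(x)+t(y)$. If $t$ is viewed as a sign, then $f$ records whether two signs agree. We have $f(x,y)=f(y,x)=f(-x,-y)$, and
\begin{gather}
f(x,x)=1,\qquad f(x,-y)=f(x,y)+1,\qquad f(1,2)=0,\label{eqn:f1}\\
f(x,y)=f(x,y-x)+f(x-y,y)\quad\text{for }x\neq y,\label{eqn:f2}\\
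f(x,-y)+f(y,-z)+f(z,-x)=0.\label{eqn:f3}
\end{gather}

\subsection{Fixed curves}

\begin{prop}\label{prop:curve}
Let $G\subset\SO_5$ have a normal subgroup $H$ of odd prime order $p$, whose centralizer $Z$ has index two. If $X^H$ contains a curve without $Z$-fixed points, then the action is not linearizable.
\end{prop}

\begin{proof}
Since $X^H$ contains a curve, we may identify the character group of $H$ with $\bF_p$ so that $V$ has weights
\begin{equation}\label{eqn:types}
(1,-1,0,0,0)\qquad\text{or}\qquad(1,1,-1,-1,0).
\end{equation}
Elements of $G\setminus Z$ change the signs of all weights.

Let $Y$ be a $G$-threefold. Call a smooth irreducible subvariety $F\subseteq Y^H$ {\em marked} if it is rational and $Z$-invariant and, in case $Z$ is abelian, has no $Z$-fixed point. Points count as rational. This property is unaffected by equivariant blowups and by projectivizing equivariant vector bundles.

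Marked points occur only when $Z$ is nonabelian. As $Z$ acts faithfully on the tangent space, the weights at such a point have the form $(u,u,l)$. This triple is not stable under change of sign, so the point is not fixed by $G$. It follows that the normal weights of any marked component $F$ of $Y^H$ take at most two values $a,b$. Moreover, if $F$ is $G$-invariant, it is a curve and $a=-b$. Put
$$
c(F)=\begin{cases}f(a,b)&\text{if $F$ is not $G$-invariant},\\ f(b,-2b)&\text{if $F$ is $G$-invariant},\end{cases}
$$
with $a=b$ when there is only one value. Let $I_1(Y)$ be the sum of $c(F)$ over the $G$-orbits of marked components.

Blow up a center $B$. Proper transforms keep their contributions, and a new component over $B'$ is marked exactly when $B'$ is. We go through the marked components $B'$ of $B^H$.
\begin{itemize}
\item $B'$ is a curve with nonzero normal weights $(a,b)$. It is replaced by a surface if $a=b$, and otherwise by two curves with weights $(a,b-a)$ and $(a-b,b)$. If $B'$ is not $G$-invariant, the sum is preserved by \eqref{eqn:f2}. If it is $G$-invariant, the two curves form one orbit, which contributes $f(b,-2b)$.
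\item $B'$ is a curve with normal weights $(a,0)$. It is not $G$-invariant, and the new curve contributes $f(a,-a)=0$.
\item $B'$ is an isolated point of $B$, with weights $(u,u,l)$. If $u,l\neq0$, it is replaced by a plane when $u=l$, and otherwise by a line with normal weights $(u,l-u)$ and a point with weights $(u-l,u-l,l)$. Again \eqref{eqn:f2} applies. If $u$ or $l$ vanishes, the normal weights of the new component take two opposite values, and it contributes $0$.
\item $B'$ is a point on a curve of $B$, with tangent weight $l\neq0$. The nonabelian group $Z$ acts irreducibly on the normal plane, so the normal weights are $(u,u)$. If $u\neq0$, the point is replaced by a curve with normal weights $(u,l)$. If $u=0$, no component is lost or created.
\end{itemize}
Thus $I_1$ is a birational invariant.

Put $\epsilon=0$ if $Z$ is abelian and $\epsilon=1$ otherwise. We claim that $I_1(\bP(W))=\epsilon$ for every linear action. If $Z$ is abelian, nothing is marked. Otherwise the weights of $W$ are stable under change of sign and not all distinct, so they are $(u,u,-u,-u)$ or $(0,0,b,-b)$. The first case gives $f(2u,2u)=1$. The second gives an invariant line and one orbit of points, with total $f(b,-2b)+f(b,2b)=1$.

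In the first case of \eqref{eqn:types}, $X^H$ consists of an invariant marked conic with normal weights $(1,-1)$ and one orbit of points with weights $\pm(1,1,1)$. Hence $I_1(X)=f(1,-2)+\epsilon=1+\epsilon$. In the second case, $X^H$ is one orbit of lines, with normal weights $\pm(1,2)$. Since $Z$ fixes no point on these lines, it is nonabelian. Hence $I_1(X)=f(1,2)=0\neq\epsilon$.
\end{proof}

\begin{exam}
Let $\fS_3\times C_2^2$ act on the diagonal quadric by permuting three coordinates and changing the signs of the other two. Taking $H=C_3$, we recover the nonlinearizability proved in \cite[Example 9.2]{TYZ}.
\end{exam}

\subsection{Bicyclic groups}

The next invariant uses the incidence graph of the fixed loci, a finite group analog of the moment graph of \cite{GKM}. The sign $t$ selects a cycle in this graph, which plays the role of the boundary of a moment polygon. The involution $\iota$ acts freely on the cycle, and we record the monodromy of the resulting double cover.

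\begin{prop}\label{prop:bicyclic}
Let $p$ be an odd prime and $A=\sT[p]\simeq C_p^2$. The action of $G=A\rtimes\langle\iota\rangle$ on $X$ is not linearizable.
\end{prop}

\begin{proof}
Write $x\wedge y\in\bF_p$ for the determinant on the character group $A^\vee$, with $e_1\wedge e_2=1$. Let $Y$ be a $G$-threefold.

{\em Step 1: The cycle.}
A {\em vertex} is a component $P$ of $Y^A$. Its weights span $A^\vee$, so $P$ is a point or a curve. Three weights spanning $A^\vee$ cannot be stable under change of sign, so $\iota P\neq P$.

A {\em wall} is a component $F$ of $Y^H$, for a subgroup $H\subset A$ of order $p$, that properly contains a vertex. It is an $A$-invariant curve or surface, and it determines $H$. The walls through $P$ correspond to the lines in $A^\vee$ spanned by the weights at $P$. For $P\subset F$, denote by $x,x'$ the nonzero weights tangent to $F$ at $P$, and by $y,y'$ the normal weights. Then $x\wedge y$ is nonzero, and depends on $y$ only through $y|_H$, which is constant along $F$. Put
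$$
z(P,F)=\begin{cases}
f(x\wedge y,\,x\wedge y')&\text{if $F$ is a curve},\\
f(x\wedge y,\,x'\wedge y)&\text{if $F$ is a surface and $P$ is a point},\\
1&\text{if $F$ is a surface and $P$ is a curve}.
\end{cases}
$$
We have $z(\iota P,\iota F)=z(P,F)$ and
\begin{equation}\label{eqn:even}
\sum_{F\supset P}z(P,F)=0\quad\text{for every vertex }P.
\end{equation}
Indeed, if two walls pass through $P$, the two terms are equal. If there are three, use \eqref{eqn:f3}.

Put $\deg F=\sum_{P\subset F}z(P,F)$. Irrational walls may have nonzero degree, and we control them as follows. Let $\Lambda$ be the torsion-free abelian group with generators $[x]$, for $0\neq x\in A^\vee$, and relations $[-x]=-[x]$. For a curve $C$ with nontrivial $A$-action, let $\tau(C)\in\Lambda$ be the sum of the classes of the tangent weights at its fixed points. This vanishes if $C$ is rational. For a surface $F$, put $\tau(F)=\tau(C)$ if $F$ is birationally ruled over a curve $C$ of positive genus with nontrivial induced action, and $\tau(F)=0$ otherwise. For all walls, $\tau(\iota F)=-\tau(F)$.

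Call $Y$ {\em admissible} if every wall with $\tau(F)=0$ has $\deg F=0$. For walls that are curves this is automatic, because $z(P,F)$ is unchanged when $x$ is replaced by $-x$.

{\em Step 2: The invariant.}
Fix once and for all $\kappa_0:\Lambda\setminus0\to\bF_2$ with $\kappa_0(-\lambda)=\kappa_0(\lambda)+1$. Let $Y$ be admissible. For the walls with $\iota F\neq F$, choose $\kappa(F)\in\bF_2$ so that
$$
\kappa(\iota F)=\kappa(F)+1,\qquad \kappa(F)=\kappa_0(\tau(F))\ \text{ whenever }\tau(F)\neq0 .
$$
A wall with $\iota F=F$ is a curve with $y'|_H=-y|_H$, so $z$ vanishes on it. Choose a set $\Sigma$ of representatives for the $\iota$-orbits of vertices, and define
$$
I_2(Y)=\sum_{P\in\Sigma}\sum_{F\supset P}w(P,F),\qquad
w(P,F)=\begin{cases}\kappa(F)z(P,F)&\text{if }\iota F\neq F,\\ f(x\wedge y,\,-2x\wedge y)&\text{if }\iota F=F.\end{cases}
$$
Replacing $P$ by $\iota P$ in $\Sigma$ changes this by the sum \eqref{eqn:even}. Changing $\kappa$ on a pair $F,\iota F$ with $\tau(F)=0$ changes it by $\deg F=0$. So $I_2(Y)$ is independent of the choices.

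{\em Step 3: Blowups.}
Let $\tilde Y\to Y$ be a blowup with center $B$. We show that $\tilde Y$ is admissible if and only if $Y$ is, and that then $I_2(\tilde Y)=I_2(Y)$. As representatives on $\tilde Y$ we take the vertices lying over $\Sigma$. The walls of $\tilde Y$ arise in four ways.

(a) {\em As the proper transform $\tilde F$ of a wall $F\not\subseteq B$.} It is isomorphic to $F$ or to a blowup of $F$ at points, and has the same $\tau$ and the same normal $H$-weights. For each vertex $P\subset F$,
\begin{equation}\label{eqn:push}
\sum_{\tilde P\text{ over }P}z(\tilde P,\tilde F)=z(P,F).
\end{equation}
Indeed, suppose that a fixed point of the surface $F$ is blown up. If it is isolated with $x\neq x'$, use \eqref{eqn:f2}. If $x=x'$, it becomes a fixed curve, and both sides equal $1$. If it lies on a fixed curve, we gain a point with tangent weights $(x,-x)$, where $z=0$. Taking $\kappa(\tilde F)=\kappa(F)$, we see that the degree and the contribution to $I_2$ are preserved.

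(b) {\em Over a wall $F\subseteq B$.} If $y|_H\neq y'|_H$, then $F$ is replaced by two copies of itself, with normal weights $(y,y'-y)$ and $(y-y',y')$. When $\iota F\neq F$, give both the value $\kappa(F)$ and use \eqref{eqn:f2}. When $\iota F=F$, the copies are exchanged by $\iota$, so exactly one has $\kappa=1$, and it contributes $w(P,F)$ over each $P$.

If $y|_H=y'|_H$, then $F$ is replaced by a ruled surface $\tilde F$ with $\tau(\tilde F)=\tau(F)$. The fiber over $P$ either is fixed pointwise or has two fixed points, with tangent weights $(x,d)$ and $(x,-d)$. By \eqref{eqn:f1}, both sides of \eqref{eqn:push} equal $1$, and we conclude as in (a).

(c) {\em Over a curve of $B^H$ that is neither a wall nor contained in a vertex.} This curve has normal $H$-weights $(y,0)$, so it is not $\iota$-invariant. The new wall has normal $H$-weights $(y,-y)$. Hence $z$ vanishes on it, and it contributes nothing.

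(d) {\em Over a subvariety of a vertex.} The wall is not $\iota$-invariant, and it is $\bP^1$, $\bP^2$, or a ruled surface over an $A$-fixed curve. Thus $\tau=0$. The degree vanishes too. This is known for $\bP^1$, and the ruled surface has two fixed sections. The plane has either three fixed points, where \eqref{eqn:f3} applies, or a fixed line and a point with $x=x'$. Either all vertices of this wall are representatives or none is, so it contributes nothing.

This proves both assertions.

{\em Step 4: Computation.}
The vertices of $X$ are the four $\sT$-fixed points. At the one with character $e_1$ the weights are $-e_1,\ e_2-e_1,\ -e_2-e_1$, and the others are obtained by symmetry. The walls are the four sides of the square and two $\iota$-invariant conics. On the sides, $z=f(1,2)=0$. Each conic contributes $f(1,-2)$. So $X$ is admissible and $I_2(X)=0$.

For a linear action on $\bP(W)$, the characters of $A$ on $W$ are $\pm a,\pm b$, where $a,b$ is a basis of $A^\vee$. There are four vertices $P_{\pm a},P_{\pm b}$, and the walls are the six lines $L_{u,v}$ joining them. Take $\Sigma=\{P_a,P_b\}$. On the invariant lines $L_{a,-a}$ and $L_{b,-b}$ we have $x\wedge y=\pm2a\wedge b$, so their contributions cancel. On the other four lines $y|_H=y'|_H$, so $z=1$. Therefore
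$$
I_2(\bP(W))=2\kappa(L_{a,b})+\kappa(L_{a,-b})+\kappa(L_{-a,b})=1,
$$
and $X$ is not equivariantly birational to $\bP(W)$.
\end{proof}

\subsection{Metacyclic groups}

The function $m$ below satisfies the relations of Manin symbols modulo $2$; compare \cite{KPT}.

\begin{prop}\label{prop:meta}
Let $G$ normalize $\sT$, with image $C_4$ in the Weyl group, and let $A=G\cap\sT$ be cyclic of order $N>2$. If $N\neq5$, the action on $X$ is not linearizable.
\end{prop}

\begin{proof}
A generator of $G/A$ acts on $A^\vee=\bZ/N$ by a residue $i$ with $i^2=-1$. In particular $4\nmid N$, so the odd part of $A$ is nontrivial. If $G$ acts faithfully on $\bP(W)=\bP^3$, this odd part has four distinct characters on $W$, permuted transitively by $G$. Thus $W$ is irreducible. For even $N$ the central involution of $A$ would then act trivially on $\bP(W)$. So we may assume that $N$ is odd and $N>5$.

We construct a function $m:(\bZ/N)^2\to\bF_2$ such that
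\begin{gather}
m(a,b)=m(b,a)=m(-a,b)=m(ia,ib),\qquad m(a,a)=0,\label{eqn:m1}\\
m(a,b)+m(b,c)+m(c,a)=0\quad\text{if }a+b+c=0,\label{eqn:m2}\\
m(1,i)=1,\qquad m(1+i,1-i)=0.\label{eqn:m3}
\end{gather}
After a change of sign, $i$ is represented by an integer with $3\le i<N/2$. Note that $1\pm i\notin\{\pm1,\pm i\}$, because $(1\pm i)^4=-4\neq1$. Let $e$ and $h$ be the indicator functions of $\{\pm1\}$ and $\{\pm2,\ldots,\pm(i-1)\}$, and set
$$
u(a,b)=e(a)h(b)+e(b)h(a),\qquad v(a,b)=e(a)e(ib)+e(ia)e(b),
$$
$$
m(a,b)=u(a,b)+u(ia,ib)+v(a,b).
$$
Properties \eqref{eqn:m1} and \eqref{eqn:m3} are immediate.

For \eqref{eqn:m2}, let $a+b+c=0$. The sum of $u$ over the three pairs equals the cyclic sum of $e(a)(h(b)+h(c))$. When $a=\pm1$, the residues $b$ and $-c$ are consecutive. So a nonzero term occurs only for the unordered triples $\pm(1,1,-2)$ and $\pm(1,i-1,-i)$, and the former have two such terms. Hence the sum of $u$ is $1$ exactly on $\pm(1,i-1,-i)$. Likewise the sum of $u(ia,ib)$ is $1$ exactly on $\pm(1,i,-1-i)$. The sum of $v$ is $1$ exactly on these two kinds of triples, which proves \eqref{eqn:m2}.

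For arbitrary $a,b,c$, put $\phi(a,b,c)=m(a,b)+m(b,c)+m(c,a)$. This vanishes when two arguments agree up to sign. From \eqref{eqn:m1} and \eqref{eqn:m2} we get
\begin{align*}
\phi(a,b,c)&=\phi(a,b-a,c)+\phi(a-b,b,c)\\
&=\phi(a,b-a,c-a)+\phi(a-b,b,c-b)+\phi(a-c,b-c,c).
\end{align*}
For a $G$-threefold $Y$, let $I_3(Y)$ be the sum of the values of $\phi$ at the weights, taken over the $G$-orbits of isolated points of $Y^A$. Such a point has stabilizer $A$, since three nonzero weights are never stable under change of sign.

In a blowup with center $B$, isolated fixed points are lost or created only at isolated points $y$ of $B^A$. If the normal weights of $B$ at $y$ are nonzero and distinct, the two identities show that the sum is preserved. Otherwise every isolated fixed point lost or created there has two weights that agree up to sign, and contributes $0$. So $I_3$ is a birational invariant.

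Normalize the identification $A^\vee=\bZ/N$ so that $V$ has weights $\pm1,\pm i,0$. Then $X^A$ is one orbit, with weights $(-1,i-1,-i-1)$. Since $m(1,1-i)=m(i,1+i)$,
$$
I_3(X)=m(i,1+i)+m(1,1+i)+m(1+i,1-i)=m(1,i)=1 .
$$
For a linear action, $W$ has weights $\pm b,\pm ib$, and $\bP(W)^A$ is one orbit, with weights $((i-1)b,(-i-1)b,-2b)$. The third is the sum of the first two, so $I_3(\bP(W))=0$.
\end{proof}

\section{Twists and atoms}
\label{sect:atoms}

We turn to $\fS_4$. Atoms and intermediate Jacobians have been combined with counts of fixed loci in \cite{CKK} and \cite{KTT}. The additional step here is to twist the threefold by a torsor, as in \cite{DR}, before counting its atoms.

\subsection{Simple eigenvalues}
Let a finite group $\Gamma$ act on $Y$. In this subsection and the next, $Y$ may be disconnected and the action need not be faithful. Consider quantum multiplication by the Euler vector field on $\mathrm H^*(Y)$, at a general point of the space of parameters given by $\Gamma$-invariant Hodge classes. Its generalized eigenspaces give the $\Gamma$-equivariant atoms of $Y$; see \cite{KKPY} and \cite[Section 2]{CKK}. Let $\nu_\Gamma(Y)$ be the number of simple eigenvalues.

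Three properties follow from the definition:
\begin{itemize}
\item Only $\Gamma$-invariant components of $Y$ contribute to $\nu_\Gamma$, since eigenvalues repeat along an orbit of components.
\item For $\Gamma'\subseteq\Gamma$ we have $\nu_\Gamma(Y)\le\nu_{\Gamma'}(Y)$, since a simple eigenvalue stays simple at a more general parameter.
\item If $\Gamma$ acts trivially on even cohomology, then $\nu_\Gamma(Y)$ equals the number $\nu(Y)$ attached to the trivial group.
\end{itemize}

We use two theorems. The first is Iritani's decomposition of the quantum cohomology of a blowup, which respects Euler vector fields \cite[Theorem 1.1, Corollary 1.2]{Iritani} and is equivariant (\cite[Section 2]{CKK}, \cite[Theorem 5.2]{Fay}). For a smooth invariant center $B$ of codimension $r$ it gives
\begin{equation}\label{eqn:iritani}
\nu_\Gamma(\Bl_BY)=\nu_\Gamma(Y)+(r-1)\nu_\Gamma(B).
\end{equation}
The second is the decomposition for projective bundles \cite{IK}, needed only without group action. It gives $\nu(\bP(\mathcal E))=\operatorname{rk}(\mathcal E)\,\nu(Y)$ for a vector bundle $\mathcal E$ on $Y$.

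In particular $\nu_\Gamma(\bP^n)=n+1$ for every action. Likewise $\nu_\Gamma(X)=4$, since the blowup of $X$ at a point is the blowup of $\bP^3$ along a conic.

\subsection{Twisting by the Klein group}
Let $\Gamma$ be $\fS_4$ or $\fA_4$. Write $\Gamma=K\rtimes\Gamma_0$, where $K$ is the normal Klein group and $\Gamma_0$ is $\fS_3$ or $C_3$. Let $D$ be $\bP^1$ with its faithful $\Gamma$-action, which is unique up to isomorphism. Let $D^\circ\subset D$ be the locus where $K$ acts freely. The complement of $D^\circ/K$ in $D/K\simeq\bP^1$ consists of three points, permuted transitively by $\Gamma_0$.

For a $\Gamma$-variety $Y$, form the quotient by the diagonal action
$$
M^\circ(Y)=(Y\times D^\circ)/K .
$$
The action $ks\cdot(y,d)=(ksy,sd)$, for $k\in K$ and $s\in\Gamma_0$, normalizes the diagonal $K$. So it descends to an action of $\Gamma$ on $M^\circ(Y)$. Let $M(Y)$ be a smooth projective equivariant compactification mapping to $D/K$. Two choices are related by blowups and blowdowns with centers over the three missing points. Such centers have no invariant component. Hence
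$$
\delta_\Gamma(Y)=\nu_\Gamma(M(Y))-2\nu_{\Gamma_0}(Y)
$$
is well defined.

\begin{lemm}\label{lemm:delta}
The number $\delta_\Gamma$ has the following properties:
\begin{enumerate}
\item $\delta_\Gamma(\Bl_BY)=\delta_\Gamma(Y)+(r-1)\delta_\Gamma(B)$, where $r$ is the codimension of $B$;
\item $\delta_\Gamma(B)=0$ if $B$ has several components, permuted transitively;
\item $\delta_\Gamma(\bP(W))=0$ for every linear representation $W$, in particular for a point;
\item $\delta_\Gamma(D)=-1$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Choose $M(Y)$ so that the closure of $M^\circ(B)$ is smooth. This closure is a choice of $M(B)$, and its blowup is a choice of $M(\Bl_BY)$. Apply \eqref{eqn:iritani} to both terms of $\delta_\Gamma$.

(2) Let $\Gamma'$ be the stabilizer of a component $B_0$. If $\Gamma'K\neq\Gamma$, then $M(B)$ has no $\Gamma$-invariant component and $B$ has no $\Gamma_0$-invariant component, so both terms vanish. Otherwise we may take $\Gamma'=\Gamma_0$. Then $K$ permutes the components simply transitively, and $B_0$ is the only one preserved by $\Gamma_0$. We may take $M(B)=B_0\times D$, with $\Gamma$ acting on $B_0$ through $\Gamma/K$. We will use this only when $\dim B\le1$, where the action on even cohomology is trivial, so both terms equal $2\nu(B_0)$. (In higher dimensions one uses the equivariant projective bundle formula instead.)

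(3) Let $\pi:D\to D/K$ be the quotient map. For $M(\bP(W))$ we may take the projectivization of the vector bundle $(\pi_*(W\otimes\cO_D))^K$ on $\bP^1$. Both terms equal $2\dim W$.

(4) The graphs of the elements of $K$ give four disjoint sections of the $\bP^1$-fibration $M^\circ(D)\to D^\circ/K$, permuted transitively by $\Gamma$. In a suitable coordinate they meet the fiber over $d$ in $d,-d,d^{-1},-d^{-1}$. The cross-ratio $(d^2-1)^2/(d^2+1)^2$ identifies $D^\circ/K$ with $\mathcal M_{0,4}$ and $M^\circ(D)$ with the universal curve. So we may take $M(D)=\overline{\mathcal M}_{0,5}$, with $\Gamma$ permuting four of the markings. This is the blowup of $\bP^2$ in an orbit of length four. Thus $\nu_\Gamma(M(D))=3$, while $2\nu_{\Gamma_0}(D)=4$.
\end{proof}

\subsection{The octahedral group}

\begin{prop}\label{prop:s4}
An action of $G=\fS_4$ on $X$ without fixed points is not linearizable.
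\end{prop}

\begin{proof}
First observe that $\Gamma=\fS_4$ or $\fA_4$ acts faithfully on every smooth irreducible invariant curve in a $\Gamma$-threefold. Otherwise $K$ would fix the curve pointwise. Its three nontrivial characters are conjugate, so all three would occur in a normal bundle of rank two.

The representation $V$ has an irreducible summand of dimension three. On the orthogonal plane $\fA_4$ acts through $C_3$, so it fixes a point $x\in X$. Projection identifies $\Bl_xX$ with the blowup of a linear $\bP^3$ along a conic, which is isomorphic to $D$. Lemma~\ref{lemm:delta} gives $\delta_{\fA_4}(X)=-1$. Since $\nu_{\fS_3}(X)=\nu_{C_3}(X)=4$ and $\nu_G(M(X))\le\nu_{\fA_4}(M(X))$, we get
\begin{equation}\label{eqn:bound}
\delta_G(X)\le-1 .
\end{equation}

Suppose now that there is a weak factorization leading from a linear $\bP(W)$ to $X$. Let $n_0$ be the number of blowups minus the number of blowdowns whose center is a single point. Define $n_C$ in the same way for centers isomorphic to a given irreducible $G$-curve $C$. Reducible centers affect neither $\nu_G$ nor $\delta_G$.

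The tangent space at a $G$-fixed point is irreducible. So no smooth invariant curve passes through the point, and its blowup has no fixed point on the exceptional divisor. The number of fixed points therefore drops by one when such a point is blown up, and is unchanged by other blowups. The representation $W$ is the sum of a character and an irreducible representation of dimension three, so $\bP(W)$ has one fixed point. As $X$ has none, $n_0=1$.

The group $G$ does not act faithfully on a curve of genus one. Let $C$ have genus at least two. The intermediate Jacobian of each threefold in the chain decomposes uniquely into irreducible principally polarized factors, and a blowup adds the Jacobians of the components of its center \cite{CG}. Count the $G$-stable factors that are equivariantly isomorphic to $\operatorname{Jac}(C)$. By Torelli's theorem, and because $\operatorname{Aut}(C)$ acts faithfully on $\operatorname{Jac}(C)$, the net change in this count is $n_C$. Both ends have trivial intermediate Jacobian, so $n_C=0$.

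Formula \eqref{eqn:iritani} now reads $4=4+2n_0+2n_D$, whence $n_D=-1$. Lemma~\ref{lemm:delta} gives $\delta_G(X)=-n_D=1$, contradicting \eqref{eqn:bound}.
\end{proof}

\section{Classification}
\label{sect:class}

It remains to prove that the conditions of Theorem~\ref{theo:main} are necessary. We assume, up to the end of that proof, that the action of $G\subset\SO(V)$ is anisotropic and linearizable. In particular:
\begin{itemize}
\item[($*$)] no abelian subgroup of $G$ acts on $V$ by five distinct characters of order at most two.
\end{itemize}
Indeed, the eigenvectors of such a subgroup are not isotropic, so it has no fixed point on $X$.

\subsection{Two reductions}

\begin{lemm}\label{lemm:torus}
Suppose that $G$ normalizes $\sT$. Then its image $\bar G$ in the Weyl group contains $-1$, and $G\cap\sT$ is cyclic. If $|\bar G|\le2$, then $G$ is dihedral.
\end{lemm}

\begin{proof}
A subgroup of $\fD_4$ not containing $-1$ preserves a vertex or a side of the square. So $-1\in\bar G$, and we may assume that $\iota\in G$. The group $\langle\sT[p],\iota\rangle$ is excluded by ($*$) for $p=2$, and by Proposition~\ref{prop:bicyclic} for odd $p$. Hence $G\cap\sT$ is cyclic. The last assertion follows, as $\iota$ inverts $\sT$.
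\end{proof}

Suppose next that $G$ preserves an orthogonal decomposition $V=U\oplus U'$, with $\dim U=3$. Multiplying elements by $\pm1$, we view $G$ as a subgroup of $\SO(U)\times\mathsf O(U')$. This affects neither the action on $X$ nor ($*$). Let $L$ be the image of $G$ in $\SO(U)$.

\begin{lemm}\label{lemm:32}
In this situation:
\begin{enumerate}
\item If $G$ contains $(k,1)$ and $(l,r)$, where $\langle k,l\rangle$ is a Klein group and $r$ is a reflection, then $G$ contains neither $(1,-1)$ nor $(1,r)$.
\item Suppose that $G\cap\SO(U)$ contains a Klein group $K$, and that either $K$ is normal in $L$ or $L\simeq\fA_5$. Then $G\simeq\fD_4$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Either element would generate, with $(k,1)$ and $(l,r)$, a group violating ($*$).

(2) The preimage $G^+$ of $\SO(U')$ fixes the two points of $X\cap\bP(U')$, so it has index two. By (1), $G$ contains no $(1,r)$ with $r$ a reflection. Thus the kernel $C$ of $G\to L$ is a cyclic subgroup of $G^+$, and the image $L^+$ of $G^+$ has index two in $L$. Since $K\subseteq L^+$, the pair $(L,L^+)$ is $(\fD_4,K)$ or $(\fS_4,\fA_4)$.

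Choose an involution $l\in L\setminus L^+$ and an involution $k\in K$ commuting with it. In any lift $(l,r)$, the element $r$ is a reflection. By (1), $C$ has odd order. A subgroup $H\subseteq C$ of prime order would be normal in $G$, with centralizer $G^+$. It would fix pointwise the conic $X\cap\bP(U)$, on which $K\subset G^+$ has no fixed point. So $C=1$ by Proposition~\ref{prop:curve}. Hence $G\simeq L$, and $\fS_4$ is excluded by Proposition~\ref{prop:s4}.
\end{proof}

\subsection{Normalizers of tori}

\begin{lemm}\label{lemm:2group}
If $G$ is a $2$-group, it is dihedral.
\end{lemm}

\begin{proof}
Suppose that $G$ has no normal Klein subgroup. Then it is cyclic, dihedral, semidihedral, or generalized quaternion \cite[Theorem 5.4.10]{Gor}. A cyclic group has a fixed point. In the last two cases, $V$ has a faithful irreducible summand. This summand has no nonzero invariant quadratic form, so it is isotropic. Thus $G$ is dihedral.

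Suppose now that $K$ is a normal Klein subgroup. Since $\det V$ is trivial, the nontrivial characters of $K$ occur in $V$ with multiplicities $(2,2,0)$, $(1,1,1)$, or $(3,1,1)$. In the first case, the identity component of the centralizer of $K$ is a maximal torus containing $K$ and normalized by $G$, contrary to Lemma~\ref{lemm:torus}. In the second case, Lemma~\ref{lemm:32}(2) gives $G\simeq\fD_4$.

In the third case, let $U$ be the three-dimensional eigenspace. Then $K$ is the diagonal subgroup of $\mathsf O(U')$. Its centralizer in $G$ has index at most two and equals $L_0\times K$, where $L_0=G\cap\SO(U)$. By Lemma~\ref{lemm:32}(1), $L_0$ contains no Klein group, so it is cyclic. On the other hand $L$ is not cyclic, as it has no fixed point on the conic $X\cap\bP(U)$. Hence $L$ is dihedral and $[L:L_0]=2$. An element $l\in L\setminus L_0$ and the involution $k\in L_0$ generate a Klein group. Multiplying by an element of $K$, we find a lift $(l,r)$ with $r$ a reflection. Since $(1,-1)\in K$, this contradicts Lemma~\ref{lemm:32}(1).
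\end{proof}

\begin{prop}\label{prop:normalizer}
If $G$ normalizes a maximal torus, then $G$ is dihedral or $G\simeq\fF_{20}$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lemm:torus} and~\ref{lemm:2group}, we may assume that $|\bar G|\ge4$ and that the cyclic group $G\cap\sT$ has a subgroup $H$ of odd prime order. The element $-1$ acts nontrivially on $H$, so it is not a commutator in $\bar G$. Thus $\bar G\neq\fD_4$. If $\bar G=C_4$, Proposition~\ref{prop:meta} gives $G\simeq\fF_{20}$.

If $\bar G$ is a Klein group, exactly one of its two reflections acts trivially on $H$. So the centralizer $Z$ of $H$ in $G$ has index two, and the weights of $H$ on $V$ are as in \eqref{eqn:types}. The centralizer of $H$ in $\SO_5$ is $\SO_2\times\SO_3$ or $\GL_2$. It acts on a curve of $X^H$ through its adjoint group $\PGL_2$, with kernel contained in $\sT$. By Proposition~\ref{prop:curve}, the image of $Z$ in $\PGL_2$ has a fixed point, hence is cyclic. The image is nontrivial, because $Z\not\subset\sT$. Therefore $Z$ lies in a unique maximal torus of $\SO_5$. This torus is normalized by $G$, and Lemma~\ref{lemm:torus}, applied to it, shows that $G$ is dihedral.
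\end{proof}

\subsection{The remaining groups}

\begin{prop}\label{prop:rest}
If $G$ normalizes no maximal torus, then $G\simeq\GL_2(\bF_3)$.
\end{prop}

\begin{proof}
If all irreducible summands of $V$ had dimension at most two, then $G$ would preserve two orthogonal nondegenerate planes, and would normalize a maximal torus. So there is a summand of dimension three, four, or five. By \cite[Corollary 1.4]{PZ}, an action of $\fA_5$ on $X$ without fixed points is not linearizable, so $G$ contains no such subgroup.

{\em Dimension three.} The group $L$ is polyhedral. Its quotient by $G\cap\SO(U)$ is a quotient of a finite subgroup of $\mathsf O_2$, hence cyclic or dihedral. So $G\cap\SO(U)$ is a nontrivial normal subgroup of $L$. Lemma~\ref{lemm:32}(2) then applies and gives a contradiction.

{\em Dimension five.} Let $G_0$ be a minimal normal subgroup. It is not scalar, so by Clifford's theorem it acts on $V$ either irreducibly or by five distinct conjugate characters. In the latter case, self-duality forces one character, hence all five, to have order at most two, contrary to ($*$). So $G_0$ acts irreducibly, and is simple because $5$ is prime. By Brauer's classification \cite{Brauer}, the only simple groups with a self-dual irreducible representation of dimension five are $\fA_5$ and $\fA_6$. In either case $G$ contains an $\fA_5$ without fixed points on $X$, a contradiction.

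{\em Dimension four.} Let $V_4$ be the summand and $G^+=G\cap\SO(V_4)$. Let $J$ be the image of $G^+$ in $\PGL_2\times\PGL_2$, with projections $L$ and $R$. Let $L_0$ and $R_0$ be the intersections of $J$ with the two factors, so that $L/L_0\simeq R/R_0$. Elements of $G\setminus G^+$ exchange the factors.

Suppose that neither $L$ nor $R$ is polyhedral. Then each normalizes a maximal torus of $\PGL_2$. If $G\neq G^+$, take the second torus to be the conjugate of the first by an element of $G\setminus G^+$. We obtain a maximal torus normalized by $G$, contrary to assumption. So we may assume that $R$ is polyhedral.

If $R_0=1$, then $J$ is the graph of an isomorphism $L\simeq R$. If this isomorphism is conjugation in $\PGL_2$, then $V_4|_{G^+}$ has irreducible summands of dimensions one and three, which is impossible. Otherwise $R\simeq\fA_5$, and the commutator subgroup of $G^+$ is an $\fA_5$ acting irreducibly on $V_4$, which is also excluded.

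Thus $R_0\neq1$. So $R_0$ contains a Klein group $K$, which we take to be normal in $R$ unless $R=\fA_5$, and $|R/R_0|$ divides $6$. The element $-1\in\SO(V_4)$ is a commutator of lifts of elements of $K$. Hence $G^+$ is the full preimage of $J$.

We claim that $L$ contains no Klein group. Such a group could be written $\langle a,b\rangle$ with $a\in L_0$. Choose an involution $b'$ with $(b,b')\in J$: take $b'\in K$ if $b\in L_0$, and a transposition in $R=\fS_4$ otherwise. Choose an involution $a'\in K$ that commutes with $b'$ and differs from it. Then $\langle(a,a'),(b,b')\rangle\subset J$ is conjugate to a diagonally embedded Klein group. Its preimage acts on $V_4$ by four distinct characters of order two, which violates ($*$).

In particular $L\not\simeq R$, so $G=G^+$. As $V_4$ is irreducible, $L$ is not cyclic. Hence $L=\fD_n$ with $n\ge3$ odd. If $L_0\neq1$, it contains a rotation subgroup of odd prime order. This lifts to a normal subgroup $H\subset G$ whose centralizer has index two and contains the preimage of $K$. The locus $X^H$ consists of two lines, on which $K$ has no fixed point. This contradicts Proposition~\ref{prop:curve}.

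So $L_0=1$, which forces $L\simeq\fS_3$ and $R\simeq\fS_4$. Thus $J$ is the graph \eqref{eqn:graph}, and $G\simeq\GL_2(\bF_3)$.
\end{proof}

Propositions~\ref{prop:normalizer} and~\ref{prop:rest}, together with Section~\ref{sect:lin}, prove Theorem~\ref{theo:main}.

\subsection{Stable linearizability}

\begin{coro}\label{coro:sylow}
For a finite group $G$ acting faithfully on $X$, the following are equivalent:
\begin{enumerate}
\item the action is stably linearizable;
\item every abelian subgroup of $G$ has a fixed point;
\item the action of a $2$-Sylow subgroup of $G$ is linearizable.
\end{enumerate}
In particular, stably linearizable actions of $2$-groups on $X$ are linearizable.
\end{coro}

The equivalence of (1) and (2) is \cite[Theorem 4.1]{CTZuni}.

\begin{proof}
That (1) implies (2) follows from \cite[Appendix]{RY}. That (3) implies (1) follows from Springer's theorem \cite[Proposition 5.3]{HT}. Assume (2). Then ($*$) holds, and this is the only consequence of linearizability that enters Lemma~\ref{lemm:2group}, including its use of Lemmas~\ref{lemm:torus} and~\ref{lemm:32} for $2$-groups. So a $2$-Sylow subgroup is dihedral or is not anisotropic. Apply Propositions~\ref{prop:dihedral} and~\ref{prop:iso}.
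\end{proof}

\begin{exam}
The groups $C_p^2\rtimes C_2$ of Proposition~\ref{prop:bicyclic} have cyclic $2$-Sylow subgroups, as do the groups $C_N\rtimes C_4$ of Proposition~\ref{prop:meta} for odd $N>5$. Their actions on $X$ form two infinite families that are stably linearizable but not linearizable.
\end{exam}

\end{document}
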